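# Log-concave density estimation at the minimax rate in polynomial time – a fractional relaxation of the regressogram

Claude

*Autonomous unpublished manuscript*

**Abstract:** We show that in every fixed dimension $d$ a log-concave density can be estimated from $n$ observations, in time polynomial in $n$, with expected total variation error of order $n^{-2/(d+4)}$. This is the minimax rate, with no logarithmic loss. If the sampling distribution is not log-concave, the bound grows by three times its distance from the model. The estimator is a linear programming relaxation of a piecewise fit in which the number of pieces is penalized. We prove that the relaxation satisfies an oracle inequality over all partitions from a given dictionary.

## 1. Introduction

The class $\mathcal F_d$ of log-concave densities on $\mathbb R^d$ is a standard model for multivariate density estimation without smoothness assumptions (see [11]). On the line, estimation in total variation is well understood. The optimal rate $n^{-2/5}$ is attained by fast algorithms which fit piecewise polynomials, also when the model is misspecified [1, 10].

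In higher dimensions the best statistical results and the efficient algorithms concern different estimators. Diakonikolas, Kane and Stewart [13] obtained the rate $n^{-2/(d+5)}$, and Kur, Dagan and Rakhlin [19] showed that the minimax rate is $n^{-2/(d+4)}$, both up to logarithmic factors. Neither upper bound comes with a polynomial time algorithm. The maximum likelihood estimator can be approximated in polynomial time [2], and for $d\ge3$ its squared Hellinger risk is $n^{-2/(d+1)}$ up to logarithms [18, 19]. In total variation this gives $n^{-1/(d+1)}$, which is the best published bound we know of for an efficient method. To our knowledge it has remained open whether the minimax rate can be reached in polynomial time, even up to logarithms.

We answer this question affirmatively. Write $\|\cdot\|_1$ for the total variation norm, which is the $L^1$ norm on densities. For an i.i.d. sample of size $n$ from an arbitrary distribution $P$ on $\mathbb R^d$ we compute, in polynomial time, a density $\hat f_n$ with

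$$
\mathbb E\|\hat f_n-P\|_1\le 3\inf_{f\in\mathcal F_d}\|f-P\|_1+C_d\,n^{-2/(d+4)}. \tag{1}
$$

Thus $O_d(\varepsilon^{-(d+4)/2})$ observations suffice for accuracy $\varepsilon$, where the likelihood bound asks for about $\varepsilon^{-(d+1)}$. The bound (1) also removes the logarithmic factor from the minimax rate of [19].

Our starting point is the analysis of the jump penalized regressogram by Boysen, Liebscher, Munk and Wittich [9]. Their estimator pays a price $\gamma$ for each additional piece. They bound the noise on single intervals, and control it on every partition by adding these bounds over the cells (Lemmas 6 and 7 of [9]). On the line the best partition is found by dynamic programming. No such tool is available for partitions of $\mathbb R^d$ into arbitrary simplices. However, the penalty and the noise bound are both *sums over cells*. The penalty therefore still absorbs the noise if cells may be used with fractional weights. This turns the search for a partition into a linear program, whose solution never has to be rounded.

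Several other ingredients have predecessors. We compare two fits by a Scheffé test, in the tradition of [5, 12, 23]. The minimax theorem was used for density selection in [8]. Triangulations from random polytopes were used by Kur and Putterman [20], who estimate convex regression functions in polynomial time and optimally up to logarithms. Grids graded towards the boundary appear in the entropy bounds of [17]. For squared and logarithmic loss, the specialist algorithms of [15] give another way to compete with all partitions from a dictionary.

Section 2 defines the relaxation on a finite sample space. Section 3.1 contains the oracle inequality, Section 3.2 an approximation theorem for log-concave densities, and Section 3.3 the estimator and the main result. All proofs are in Section 4. The Appendix states the published results on which they rely.

## 2. Model assumptions

Let $\Omega$ be a finite set and $n\ge2$. We observe $n$ independent copies of a random variable which equals $v\in\Omega$ with probability $p_v$. It may also fall outside $\Omega$. The relative frequencies satisfy
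$$y_v=p_v+\xi_v,\qquad v\in\Omega .$$

A *mesh* $m$ is a family of $|m|$ disjoint subsets of $\Omega$, called cells, with union $S_m$. We are given a finite dictionary $\mathcal D$ of meshes and a finite set $\mathcal G$ of nonnegative functions on $\Omega$. We impose the following condition, with an integer $\nu\ge1$.

(A) *For every $\theta:\Omega\to\mathbb R$, each of the classes $\{\{g>\theta\}:g\in\mathcal G\}$ and $\{\{g<\theta\}:g\in\mathcal G\}$ has VC dimension at most $\nu$.*

The price of a mesh is
$$c_m=\nu|m|+\lceil\log(n|\mathcal D|)\rceil .$$
The logarithm is paid once per mesh, and not once per cell.

Consider nonnegative weights $u_m\le1$ and $u_{m,B,g}$, for $m\in\mathcal D$, $B\in m$, $g\in\mathcal G$, such that
$$
\sum_g u_{m,B,g}=u_m\quad(B\in m),\qquad\quad \sum_m u_m\mathbf 1_{S_m}\le1 . \tag{2}
$$
They define at each $v\in\Omega$ the probability measure
$$
\mu_v^u=\sum_{m,B,g}u_{m,B,g}\mathbf 1_B(v)\,\delta_{g(v)}+\Big(1-\sum_m u_m\mathbf 1_{S_m}(v)\Big)\delta_0 .
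$$
Let $f_u(v)$ be its mean, and put $\#u=\sum_m u_mc_m$. For $0<\delta<1$, let $U_\delta$ be the polytope of all $u$ which satisfy (2) and $|\sum_vf_u(v)-1|\le\delta$.

We call the elements of $U_\delta$ *fractional regressograms*, and those with weights in $\{0,1\}$ *regressograms*. A regressogram selects meshes with disjoint supports, uses one function from $\mathcal G$ on each of their cells, and vanishes elsewhere.

For $\gamma>0$ and $u,z\in U_\delta$ define
$$
H_\gamma(u,z)=\gamma(\#u-\#z)+\sum_{v}\iint\operatorname{sign}(b-a)\Big(y_v-\frac{a+b}2\Big)\,\mu^u_v(da)\,\mu^z_v(db), \tag{3}
$$
where $\operatorname{sign}0=0$. A positive value means that $z$ is preferred to $u$. Our estimate is a fractional regressogram to which no other is preferred.

**Lemma 1.** *If $U_\delta\neq\varnothing$, there is $\hat u\in U_\delta$ with*
$$
H_\gamma(\hat u,z)\le0\qquad(\text{for all }z\in U_\delta). \tag{4}
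$$
*For rational data it can be computed in time polynomial in $|\Omega|$, $|\mathcal G|$, $\sum_m|m|$ and the bit length of the data.*

The next lemma replaces the interval bound of [9]. For $\theta\ge0$ put $s_g=\operatorname{sign}(\theta-g)-\operatorname{sign}\theta$ and
$$
Z_m=\sum_{B\in m}\max_{g\in\mathcal G}\Big|\sum_{v\in B}\xi_vs_g(v)\Big| .
$$

**Lemma 2.** *There is an absolute integer constant $\kappa$ with the following property. Assume (A), and fix $\theta\ge0$ and $0<\eta\le1$. Then, with probability at least $1-1/n$,*
$$
Z_m\le\eta\,p(S_m)+\frac{\kappa}{n\eta}\,c_m\qquad(\text{for all }m\in\mathcal D). \tag{5}
$$

## 3. Rates of convergence

### 3.1. An oracle inequality

The relaxed estimate competes with every regressogram.

**Theorem 1.** *Assume (A), $0<\eta\le1$ and $\gamma\ge\kappa/(n\eta)$. Let $z\in U_\delta$ be a nonrandom regressogram. With probability at least $1-3/n$, every solution $\hat u$ of (4) satisfies*
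$$
\|f_{\hat u}-f_z\|_1\le2\|p-f_z\|_1+2\gamma\,\#z+2\eta+2\sqrt{\frac{\log n}{n}} .
$$

As a first illustration, let $\mathcal H_k$ be the set of probability vectors on $\{1,\dots,N\}^d$ which are constant on the cells of some partition into at most $k$ boxes. The partition need not come from a tree.

**Corollary 1.** *There are an absolute constant $C$ and an estimator $\hat p$, computable in time polynomial in $n$ and $N^d$, such that for every distribution $p$ on $\{1,\dots,N\}^d$*
$$
\mathbb E\|\hat p-p\|_1\le3\inf_{\theta\in\mathcal H_k}\|\theta-p\|_1+C\sqrt{\frac{kd\log(nN)}{n}} .
$$

The algorithm of [14] for this problem is much faster, but the power of the logarithm in its sample bound grows with $d$.

### 3.2. Approximation of log-concave densities

Let $T\subset\mathbb R^d$ be a simplex with barycentric coordinates $\lambda_0,\dots,\lambda_d$, and let $q\in\mathbb N$. Split $T$ into the sets $R_0,\dots,R_d$, where $R_l$ consists of the points whose first maximal coordinate is $\lambda_l$. Split $R_l$ further according to which of the intervals
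$$
I_i=\big[\,((i-1)/q)^3,\ (i/q)^3\big),\qquad i=1,\dots,q,
$$
contains each of the other $d$ coordinates. This gives a partition $m(T,q)$ of $T$ into $(d+1)q^d$ convex cells, some of which are empty.

Let $\rho=n^{-r}$ for an integer $r$ to be chosen. We specify the objects of Section 2 as follows.

- $\Omega=\rho\mathbb Z^d\cap[-n,n]^d$. The point $v$ represents the pixel $v+[-\rho/2,\rho/2)^d$. For a vector $\theta$ on $\Omega$, let $\bar\theta$ be the function which equals $\rho^{-d}\theta(v)$ on the pixel of $v$ and vanishes outside the pixels.
- $\mathcal D$ consists of the traces on $\Omega$ of all $m(T,q)$, where $T$ has its vertices in $\Omega$ and $q\le n$.
- $\mathcal G$ consists of the functions $\rho^d\Lambda(\alpha(v))$, where $\alpha$ is affine with coefficients in $\rho\mathbb Z\cap[-1/\rho,1/\rho]$. Here $\Lambda(t)=(1+1/n)^{\lfloor nt\rfloor}$ for $|t|\le n$, extended by constants outside $[-n,n]$.

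The function $\Lambda$ is a rational substitute for the exponential. For fixed $d$ and $r$, all three sets have size polynomial in $n$. Put
$$\varepsilon=1/\lceil n^{2/(d+4)}\rceil .$$
We consider densities with the following envelope.

(B) $f(x)\le Ae^{-|x|/A}$ *for all $x\in\mathbb R^d$.*

**Theorem 2.** *The above dictionary satisfies (A) with $\nu=d+1$. Moreover, for every $A\ge1$ there are integers $r,C_1,n_0$, depending only on $d$ and $A$, such that the following holds for $n\ge n_0$. Every $f\in\mathcal F_d$ satisfying (B) admits a regressogram $z\in U_{C_1\varepsilon}$ with*
$$
\|f-\bar f_z\|_1\le C_1\varepsilon,\qquad \#z\le C_1\varepsilon^{-d/2}.
$$

### 3.3. The estimator and its risk

We describe the estimator for $2n$ observations $X_1,\dots,X_{2n}$. This affects only the constant in (1). Let $A=A(d)$ be the constant of Lemma 5 below, and take $r$ and $C_1$ from Theorem 2.

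1. Every affinely independent $(d+1)$-tuple from $X_{n+1},\dots,X_{2n}$ defines barycentric coordinates, and hence a simplex $\{\lambda_j\ge-1\text{ for all }j\}$. Among those simplices which contain at least half of these $n$ observations, choose one of least volume. Change coordinates affinely so that it becomes the standard simplex.
2. In the new coordinates, compute the pixel frequencies $y_v$ of $X_1,\dots,X_n$.
3. Solve (4) with $\delta=C_1\varepsilon$ and $\gamma=\kappa/(n\varepsilon)$. Normalize $\bar f_{\hat u}$ to have integral one, and transform it back to the original coordinates.

If step 1 finds no simplex, or if $n$ is below a constant depending on $d$, we return a fixed density. In counting time, an arithmetic operation or comparison on the observations in steps 1 and 2 is one step. Step 3 involves rational numbers only, and is counted in bit operations.

**Theorem 3.** *For every fixed $d\ge1$ this estimator is computed in time polynomial in $n$, and it satisfies (1) for every Borel probability measure $P$ on $\mathbb R^d$.*

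Together with a standard lower bound, this determines the minimax risk up to constants.

**Corollary 2.** *For every $d\ge1$, with constants depending only on $d$,*
$$
\inf_{\tilde f_n}\sup_{f\in\mathcal F_d}\mathbb E\|\tilde f_n-f\|_1\asymp n^{-2/(d+4)} .
$$
*The same holds if the infimum is restricted to polynomial time estimators.*

**Discussion.** The absence of a logarithm comes from the two levels of the dictionary. Locating a simplex costs $\log n$, but only $O(\varepsilon^{-d/2}/\log n)$ simplices are needed. The remaining accuracy is supplied by meshes whose cells are determined by the simplex and by $q$, and these cells have a constant price. The linear program stays small because the functions on different cells of a mesh have separate variables.

The result concerns what is possible in polynomial time, and we do not propose the estimator for practical use. The exponent of the running time is large and grows with $d$. The estimate is a histogram, and in general it is not log-concave. We do not claim that the factor 3 in (1) is optimal.

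## 4. Proofs

**Some additional notation.** The volume of a set $S\subset\mathbb R^d$ is $|S|$. The letters $c,C$ denote positive constants which may change from line to line. They are absolute in Sections 4.2 and 4.3. Elsewhere they may depend on $d$, and on $A$ where (B) is assumed. We repeatedly use that a convex set of volume $V$ inside a ball of radius $R$ contains a ball of radius $cV/R^{d-1}$.

### 4.1. Technical tools

We begin with approximation on a single simplex.

**Lemma 3.** *Let $w:T\to[0,a]$ be concave and $q\in\mathbb N$. There is a function $\tilde w:T\to[0,(2d+1)a]$, affine on each cell of $m(T,q)$, with*
$$\int_T|w-\tilde w|\le Ca|T|q^{-2}.$$

*Proof.* For $q<9d(d+1)$ take $\tilde w=0$. Otherwise it suffices, by symmetry and affine invariance, to treat $R_0$ in the simplex $T=\{\lambda\in\mathbb R_+^d:\sum_j\lambda_j\le1\}$. On $R_0$ we have $\sum_{j\geq1}\lambda_j\le d/(d+1)$.

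Let $h_i$ be the length and $t_i$ the midpoint of $I_i$, and put $J_i=[t_i-dh_i,t_i+dh_i]$. We have $h_i\le3i^2/q^3\le 3/q$, and $t_i\ge i^3/(8q^3)$ for $i\ge2$. Hence, for $i\ge48d$,
$$
h_i\le12\,t_i^{2/3}/q,\qquad J_i\subset[t_i/2,\,3t_i/2]. \tag{6}
$$
It follows that $|qt^{1/3}-i|\le C$ for $t\in J_i$. So every point lies in at most $C$ of these intervals.

Consider a box $I_{i_1}\times\dots\times I_{i_d}$ which meets $R_0$. If some $i_j<48d$, put $\tilde w=0$ on its cell. Such boxes have total volume at most $Cq^{-3}$.

Otherwise let $x$ be the center of the box, and let $x_j^\pm=x\pm dh_{i_j}e_j$. By (6) these points have positive coordinates. Their coordinate sums are at most
$$\frac d{d+1}+\frac{9d}{2q}\le1-b,\qquad b=\frac1{2d+2}.$$
Their convex hull contains the box. Let $\tilde w$ be a supporting affine function of $w$ at $x$. The function $\tilde w-w$ is convex and nonnegative, and the sum of its values at $x_j^+$ and $x_j^-$ equals
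$$\Delta_j(x)=2w(x)-w(x_j^+)-w(x_j^-)\le2a .$$
Therefore $0\le\tilde w-w\le\sum_j\Delta_j(x)$ on the box. This gives the claimed range of $\tilde w$.

Fix $j$ and all indices other than $i=i_j$. The corresponding centers lie on a line in direction $e_j$. On this line $w$ is a concave function of $t=\lambda_j\in[0,t^*]$ with values in $[0,a]$, and all relevant intervals $J_i$ lie in $(0,t^*-b]$. Let $\sigma$ be the measure $-w''$ restricted to $(0,t^*-b]$. The left slope at $t$ is at most $a/t$, and the right slope at $t^*-b$ is at least $-a/b$. Thus $\sigma([t,\infty))\le Ca/t$. Since $\Delta_j\le dh_i\,\sigma(J_i)$, we obtain from (6)
$$
\sum_ih_i\Delta_j\le\frac C{q^2}\int t^{4/3}\,\sigma(dt)\le\frac{Ca}{q^2}\int_0^1t^{-2/3}\,dt\le\frac{Ca}{q^2}.
$$
Multiply by the other side lengths, and sum over the other indices and over $j$. □

The next lemma supplies the simplices. Its essential feature is that the bound (7) contains no logarithm.

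**Lemma 4.** *Let $f\in\mathcal F_d$ satisfy (B), and let $0<\varepsilon\le c$. There is a family $\mathcal T$ of simplices with disjoint interiors, contained in the ball of radius $C\log(1/\varepsilon)$ about the origin, with the following properties.*

(i) *$\#\mathcal T\le C\varepsilon^{-d/2}/\log(1/\varepsilon)$, and $f$ has mass at most $C\varepsilon$ outside $\bigcup\mathcal T$.*

(ii) *On $T\in\mathcal T$ we have $f=\exp(\ell_T+w_T)$. Here $\ell_T$ is affine with $-C\log(1/\varepsilon)\le\ell_T\le C$, and $w_T$ is concave with $0\le w_T\le a_T\le4d$.*

(iii) *The numbers $V_T=a_T|T|\max_Te^{\ell_T}$ satisfy*
$$
\sum_{T\in\mathcal T}V_T^{d/(d+2)}\le C. \tag{7}
$$

*Proof.* We take $f$ upper semicontinuous. Let $M=\max f$ and $\varphi=\log(M/f)$, a convex function with minimum 0. Condition (B) and $\int f=1$ give $c\le M\le A$. Hence $K_s=\{\varphi\le s\}$ lies in the ball of radius $C(1+s)$. Put
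$$L=\lceil2\log(1/\varepsilon)\rceil+3,\qquad k=\lceil\varepsilon^{-(2d+3)/4}\rceil .$$
The mass of $f$ on $\{\varphi>L-2\}$ is at most $CL^de^{-L}\le C\varepsilon$.

1. Consider the convex body $W=\{(x,s):\varphi(x)\le s\le L\}$, and the measure $\pi$ on $W$ with density $(1+s)^{-d-2}$. Since $|K_s|\le C(1+s)^d$, we have $\pi(W)\le C$. Let $Q$ be the convex hull of $k$ independent points with law $\pi/\pi(W)$.

   The projective map $(x,s)\mapsto(x,1)/(1+s)$ preserves convex hulls and their faces, and its Jacobian is $(1+s)^{-d-2}$. It therefore takes these points to uniform points in a convex body in $\mathbb R^{d+1}$. By Theorem 4 in the Appendix,
$$
\mathbb E\,\#\{\text{facets of }Q\}\le Ck^{d/(d+2)},\qquad \mathbb E\,\pi(W\setminus Q)\le Ck^{-2/(d+2)}. \tag{8}
$$

2. Let $\psi(x)=\min\{s:(x,s)\in Q\}$, with $\min\varnothing=\infty$, and let
$$D=\{x:\varphi(x)\le L-2,\ \psi(x)>\varphi(x)+2\}.$$
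   For an integer $1\le i\le L-2$, let $N_i$ be the number of sample points in $K_i\times[i,i+1]$. It is binomial with success probability $p_i\ge c|K_i|L^{-d-2}$. Given $N_i$, the $x$-components of these points are independent and uniform on $K_i$. On their convex hull $Q_i$ we have $\psi\le i+1$.

   If $x\in D$ and $i=\max(1,\lceil\varphi(x)\rceil)$, then $x\in K_i$ and $\psi(x)>i+1$. Thus $D\subset\bigcup_i(K_i\setminus Q_i)$. Theorem 4 (i), Jensen's inequality and $\mathbb E(N_i+1)^{-1}\le(kp_i)^{-1}$ yield
$$
\mathbb E|D|\le C\sum_i|K_i|(kp_i)^{-2/(d+1)}\le L^Ck^{-2/(d+1)}\le C\varepsilon . \tag{9}
$$
   By Markov's inequality we can fix a realization in which $Q$ is simplicial and the three quantities in (8) and (9) are at most four times their bounds.

3. The lower facets of $Q$ project to a triangulation of $\{\psi<\infty\}$, and $\psi$ is affine on each of its simplices. Cut each simplex into the pieces $\{i\le\psi<i+1\}$, $i=0,\dots,L$. The closure of a piece has at most $d+3$ facets, so it can be triangulated with at most $C$ simplices. For each level $i$ we obtain a family $\mathcal T_i$ of at most $Ck^{d/(d+2)}$ simplices. The total number is at most
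$$CLk^{d/(d+2)}\le CL\,\varepsilon^{-d/2+d/(4d+8)}\le C\varepsilon^{-d/2}/\log(1/\varepsilon).$$

   On each simplex $T$ put $\ell_T=\log M-\psi$, $w_T=\psi-\varphi$ and $a_T=\sup_Tw_T$. The function $w_T$ is concave and nonnegative. Let $\mathcal T$ consist of the simplices with $a_T\le4d$. Then (ii) holds.

   Suppose $w_T(x)>4d$ for some $x\in T$. By concavity, $w_T>2$ on the copy of $T$ shrunk towards $x$ by the factor $1-1/(2d)$. This copy has volume at least $|T|/2$, and it lies in $D$ because $\psi\le L$ on $T$. So the discarded simplices have total volume at most $2|D|$. A point with $\psi=\infty$ lies in $D$ or has $\varphi>L-2$. Since $f\le A$, this proves (i).

4. Concavity gives $\int_Tw_T\ge a_T|T|/(d+1)$. For $T\in\mathcal T_i$, the region $\{x\in T,\ \varphi(x)\le s<\psi(x)\}$ lies in $W\setminus Q$, and there $\pi$ has density at least $(i+2)^{-d-2}$. Hence
$$
\sum_{T\in\mathcal T_i}V_T\le Ce^{-i}(i+2)^{d+2}k^{-2/(d+2)} .
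$$
   By Hölder's inequality,
$$
\sum_{T\in\mathcal T_i}V_T^{d/(d+2)}\le(\#\mathcal T_i)^{2/(d+2)}\Big(\sum_{T\in\mathcal T_i}V_T\Big)^{d/(d+2)}\le Ce^{-id/(d+2)}(i+2)^d ,
$$
   because the powers of $k$ cancel. Summation over $i$ gives (7). □

Finally we show that step 1 of the estimator finds the correct affine scale.

**Lemma 5.** *There is $A=A(d)$ with the following property. Let $f\in\mathcal F_d$, $\|f-P\|_1\le2/3$ and $n\ge C$. With probability at least $1-1/n$, step 1 finds a simplex, and the image of the law $f$ in the new coordinates has a density satisfying (B).*

*Proof.* Step 1 is affine equivariant, so we may assume that $f$ has mean zero and identity covariance. Theorem 5 then gives $f(x)\le Ce^{-c|x|}$. Write $F$ for the law of $f$, and $P_n$ for the empirical law of the observations used in step 1.

Intersections of $d+1$ half-spaces form a VC class. By Theorem 6, with probability at least $1-1/n$ all such sets satisfy $|P_n(S)-P(S)|\le1/100$. On this event
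$$
|P_n(S)-F(S)|\le1/3+1/100 .
$$
In particular, $P_n(S)\ge1/2$ implies $F(S)\ge1/7$.

Fix a simplex $S_0$ with $|S_0|\le C$ and $F(S_0)\ge0.99$. It contains more than half of the observations, and so these do not lie in a hyperplane. Choose $d+1$ of them which span a simplex of maximal volume. With respect to this simplex, every observation in $S_0$ has barycentric coordinates in $[-1,1]$. Thus step 1 has a candidate of volume at most $(d+2)^d|S_0|$.

The chosen simplex $S$ therefore satisfies $|S|\le C$ and $F(S)\ge1/7$. By the envelope of $f$, its intersection with a ball of radius $C$ about the origin has volume at least $c$. So $S$ contains a ball of radius $c$ with center at distance at most $C$ from the origin. Since $|S|\le C$, convexity gives $\operatorname{diam}S\le C$. The change of coordinates and its inverse thus have bounded coefficients, and (B) follows. □

### 4.2. Behavior of the empirical process

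*Proof of Lemma 2.* We have
$$s_g=\mathbf 1_{\{g<\theta\}}-\mathbf 1_{\{g>\theta\}}-\mathbf 1_{\{\theta>0\}}.$$
Fix a cell $B$ and let $N_B$ be the number of observations in it. Symmetrize, and apply Theorem 6 (i) conditionally on the sample to each of the three terms. By (A) this gives
$$
\mathbb E\max_g\Big|\sum_{v\in B}\xi_vs_g(v)\Big|\le\frac Cn\,\mathbb E\sqrt{\nu N_B}\le C\sqrt{\frac{\nu\,p(B)}n}.
$$
By the Cauchy–Schwarz inequality, $\mathbb EZ_m\le C\sqrt{\nu|m|\,p(S_m)/n}$.

Now $Z_m$ is the maximum of $\sum_v\xi_vh(v)$ over the functions $h=\sum_{B\in m}\pm s_{g_B}\mathbf 1_B$, and these satisfy $|h|\le2\cdot\mathbf 1_{S_m}$. Apply Theorem 6 (ii) with $t=\log(n|\mathcal D|)$. With probability at least $1-1/(n|\mathcal D|)$,
$$
Z_m\le C\sqrt{\frac{c_m\,p(S_m)}n}+\frac{Cc_m}n\le\eta\,p(S_m)+\frac{\kappa c_m}{n\eta}.
$$
A union bound over $\mathcal D$ finishes the proof. □

### 4.3. The fractional estimator

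*Proof of Lemma 1.* The function $H_\gamma$ is affine in each argument, and $H_\gamma(z,z)=0$ by antisymmetry. The minimax theorem gives
$$\min_u\max_zH_\gamma(u,z)=\max_z\min_uH_\gamma(u,z)\le0 .$$

Write $U_\delta=\{z:Gz\le h\}$ and $H_\gamma(u,z)=\alpha(u)+\beta(u)^\top z$, with $\alpha$ and $\beta$ affine. All coefficients are obtained by summation over $\Omega$. By duality, (4) is equivalent to the existence of $w\ge0$ with
$$
G\hat u\le h,\qquad G^\top w=\beta(\hat u),\qquad\alpha(\hat u)+h^\top w\le0 .
$$
This is a linear system in $(\hat u,w)$ of polynomial size, so it can be solved in polynomial time [21]. □

*Proof of Theorem 1.* Let $\theta=f_z$. Since $z$ is a regressogram, $\mu_v^z$ is the point mass at $\theta_v$. For every $a$,
$$
\operatorname{sign}(\theta_v-a)\Big(y_v-\frac{a+\theta_v}2\Big)\ge\frac{|\theta_v-a|}2-|p_v-\theta_v|+\xi_v\operatorname{sign}(\theta_v-a).
$$
Integrate with respect to $\mu_v^{\hat u}$, apply Jensen's inequality to the first term on the right, and sum over $v$. By (4),
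$$
\tfrac12\|f_{\hat u}-\theta\|_1+\gamma\,\#\hat u\le\|p-\theta\|_1+\gamma\,\#z+|R(\hat u)|, \tag{10}
$$
where
$$
R(u)=\sum_v\xi_v\int\operatorname{sign}(\theta_v-a)\,\mu_v^u(da)=\sum_v\xi_v\operatorname{sign}\theta_v+\sum_{m,B,g}u_{m,B,g}\sum_{v\in B}\xi_vs_g(v).
$$

By Hoeffding's inequality, the first sum on the right has modulus at most $\sqrt{\log n/n}$ with probability at least $1-2/n^2$. By the first constraint in (2), the second sum has modulus at most $\sum_mu_mZ_m$. On the event (5), the second constraint in (2) gives, simultaneously for all $u\in U_\delta$,
$$
\sum_mu_mZ_m\le\eta\sum_vp_v\sum_mu_m\mathbf 1_{S_m}(v)+\gamma\,\#u\le\eta+\gamma\,\#u .
$$
Insert these bounds into (10). The term $\gamma\,\#\hat u$ cancels, and the claim follows. □

*Proof of Corollary 1.* Let $\mathcal D$ consist of all boxes, each regarded as a mesh with one cell. Let $\mathcal G$ consist of the constants in $[0,1]$ which are multiples of $1/(nN^d)$. The classes in (A) are nested, so we may take $\nu=1$.

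Rounding down the values of $\theta\in\mathcal H_k$ gives a regressogram $z\in U_{1/n}$ with $\|f_z-\theta\|_1\le1/n$ and $\#z\le Ckd\log(nN)$. We may assume $kd\log(nN)\le n$, since the claim is trivial otherwise. Apply Theorem 1 with a rational $\eta\le1$ within a factor two of $\sqrt{kd\log(nN)/n}$, and with $\gamma=\kappa/(n\eta)$. Let $\hat p$ be $f_{\hat u}$ normalized. Normalization costs at most $1/n$, and the exceptional event costs at most $6/n$. □

### 4.4. Estimation of log-concave densities

*Proof of Theorem 2.* The function $\Lambda$ is a nondecreasing, right continuous step function. Hence $\{g>\theta\}$, and likewise the complement of $\{g<\theta\}$, has the form $\{v:\alpha(v)\ge\tau_v\}$. The thresholds $\tau_v\in[-\infty,\infty]$ do not depend on $\alpha$. A point with an infinite threshold belongs to no shattered set. Since the affine functions form a space of dimension $d+1$, condition (A) follows from Theorem 6 (iii).

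We construct $z$ in three steps. In bounds of the form $n^{\pm C}$ the exponent does not depend on $r$. We take $r$ larger than all these exponents by at least 2, and then take $n$ large. Note that $\varepsilon^{-d/2}\le n$ and $(\log n)^C/n\le\varepsilon$.

1. *Vertices in $\Omega$.* Take $\mathcal T$ from Lemma 4, and discard the simplices of volume below $n^{-2}$. Their total volume is at most $C/n$. In each remaining $T$, the centroid has distance at least $n^{-C}$ from the boundary. Shrink $T$ towards its centroid by the factor $1-1/n$, and round the vertices to $\Omega$. The resulting simplex $T'$ lies in the interior of $T$, and
$$|T\setminus T'|\le d|T|/n+n^C\rho .$$
   So the simplices $T'$ are disjoint, and $f$ has mass at most $C\varepsilon$ outside their union.

2. *Meshes.* Put $q_T=\max(1,\lceil\varepsilon^{-1/2}V_T^{1/(d+2)}\rceil)$. By (7), $q_T\le n$. Apply Lemma 3 to $w_T$ on $T'$ with $q=q_T$. Define $\tilde f=\exp(\ell_T+\tilde w_T)$ on $T'$, and $\tilde f=0$ elsewhere. Since $w_T$ and $\tilde w_T$ are bounded by a constant, (7) gives
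$$
\|f-\tilde f\|_1\le C\varepsilon+C\sum_TV_Tq_T^{-2}\le C\varepsilon+C\varepsilon\sum_TV_T^{d/(d+2)}\le C\varepsilon .
$$
   In the same way,
$$
\sum_Tq_T^d\le C\,\#\mathcal T+C\varepsilon^{-d/2}\sum_TV_T^{d/(d+2)}\le C\varepsilon^{-d/2}. \tag{11}
$$

3. *Values in $\mathcal G$.* By (11) there are at most $Cn$ cells. On a cell $B$, the function $\alpha_B=\log\tilde f$ is affine and takes values in $[-C\log n,C]$.

   If $|B|<n^{-2}$, replace $\alpha_B$ by 0. These replacements cost at most $C/n$ in total. Otherwise $B$ contains a ball of radius $n^{-C}$, so the coefficients of $\alpha_B$ are bounded by $n^C$. Round them to $\rho\mathbb Z$, which changes $\alpha_B$ by at most $n^C\rho$ on $[-n,n]^d$.

   Let $z$ use the meshes $m(T',q_T)$, with the function $\rho^d\Lambda(\alpha_B)$ on $B\cap\Omega$. Both $\tilde f$ and $\bar f_z$ are bounded by $C$. The pixels which meet the boundary of some cell have total volume at most $n^C\rho$, because the cells are convex. On any other pixel of $B$, the function $\alpha_B$ varies by at most $n^C\rho$. Finally, $\Lambda(t)=\exp(t+O((1+|t|)/n))$ for $|t|\le n$. Altogether $\|\tilde f-\bar f_z\|_1\le(\log n)^C/n\le\varepsilon$.

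This proves $\|f-\bar f_z\|_1\le C_1\varepsilon$, and hence also $z\in U_{C_1\varepsilon}$. Since $\log(n|\mathcal D|)\le Cr\log n$, Lemma 4 (i) and (11) yield
$$
\#z\le C\sum_Tq_T^d+Cr\,\#\mathcal T\log n\le C_1\varepsilon^{-d/2},
$$
after enlarging $C_1$ if necessary. □

*Proof of Theorem 3.* Step 1 examines at most $n^{d+1}$ simplices, and step 2 takes polynomial time. The polytope in step 3 does not depend on the data, and it is nonempty for large $n$ by Theorem 2. All numbers in (3) are rational with polynomial bit length. So the claim on the running time follows from Lemma 1.

For the risk bound we may assume that $n$ is large. Fix $f\in\mathcal F_d$. It suffices to show
$$\mathbb E\|\hat f_n-P\|_1\le3\|f-P\|_1+C\varepsilon .$$
The left side is at most 2, so we may assume $\|f-P\|_1\le2/3$.

Condition on $X_{n+1},\dots,X_{2n}$, on the event of Lemma 5, and work in the new coordinates. This does not change total variation distances. Let $z$ be the regressogram which Theorem 2 assigns to $f$. It does not depend on $X_1,\dots,X_n$. The pixel probabilities $p_v$ of $P$ satisfy
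$$
\|p-f_z\|_1\le\|P-\bar f_z\|_1\le\|P-f\|_1+C_1\varepsilon .
$$
Moreover,
$$\gamma\,\#z\le\frac{\kappa C_1\varepsilon^{-d/2}}{n\varepsilon}\le C\varepsilon,\qquad \sqrt{\frac{\log n}{n}}\le C\varepsilon .$$
Theorem 1 with $\eta=\varepsilon$ now gives, with conditional probability at least $1-3/n$,
$$
\|\bar f_{\hat u}-P\|_1\le\|f_{\hat u}-f_z\|_1+\|\bar f_z-P\|_1\le3\|P-f\|_1+C\varepsilon .
$$
Normalization changes $\bar f_{\hat u}$ by at most $\delta=C_1\varepsilon$. The exceptional events have total probability at most $4/n$, and so contribute at most $8/n$ to the risk. □

*Proof of Corollary 2.* The upper bound is Theorem 3. The lower bound is known (see [19]), and we recall the argument.

Let $f_0$ be the density on $[0,1]^d$ proportional to $2d-|x|^2$. Fix a smooth function $\chi\ne0$ with compact support in $(0,1)^d$ and integral zero. Divide $[0,1]^d$ into cubes of side $h=1/\lceil n^{1/(d+4)}\rceil$ with lower corners $x_j$, and put
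$$
f_\omega(x)=f_0(x)+ch^2\sum_j\omega_j\,\chi\big((x-x_j)/h\big),\qquad\omega\in\{0,1\}^{h^{-d}} .
$$
For small $c$ these densities are concave and bounded away from zero on the cube, and hence log-concave. Changing one $\omega_j$ gives an $L^1$ distance of order $h^{d+2}$, and a squared Hellinger distance of at most $Cc^2h^{d+4}\le Cc^2/n$. Assouad's lemma [12, Chapter 15] bounds the minimax risk from below by a multiple of $h^{-d}h^{d+2}=h^2$. □

## Appendix: Random polytopes and empirical processes

We collect the results quoted in Section 4.

**Theorem 4** ([3, 4, 16]). *Let $K\subset\mathbb R^D$ be a convex body, and let $K^{(k)}$ be the convex hull of $k$ independent uniform points in $K$. There is a constant $C_D$, depending only on $D$, such that*

(i) *$\mathbb E|K\setminus K^{(k)}|\le C_D|K|(k+1)^{-2/(D+1)}$ for all $k\ge0$;*

(ii) *for $D\ge2$ and $k>D$, the expected number of facets of $K^{(k)}$ is at most $C_Dk^{(D-1)/(D+1)}$.*

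**Theorem 5** ([18], Theorem 2). *There are $a,b>0$, depending only on $d$, such that every upper semicontinuous $f\in\mathcal F_d$ with mean zero and identity covariance satisfies $f(x)\le be^{-a|x|}$.*

**Theorem 6** (see [6, Chapters 12 and 13], [7, 22]). *There is an absolute constant $C$ such that the following hold.*

(i) *Let $\mathcal A$ have VC dimension at most $\nu$, where $\nu\ge1$. For fixed points $x_1,\dots,x_N$ and independent random signs $\epsilon_i$,*
$$\mathbb E\sup_{S\in\mathcal A}\Big|\sum_{i=1}^N\epsilon_i\mathbf 1_S(x_i)\Big|\le C\sqrt{\nu N}.$$

(ii) *Let $P_n$ be the empirical law of $n$ independent observations from $P$. Let $Z=\sup_h|(P_n-P)h|$, where $h$ ranges over a finite or pointwise separable class with $|h|\le2$ and $Ph^2\le\sigma^2$. For every $t>0$, with probability at least $1-e^{-t}$,*
$$Z\le2\,\mathbb EZ+C\sigma\sqrt{t/n}+Ct/n .$$

(iii) *If $\alpha$ ranges over a $\nu$-dimensional space of real functions and $\tau$ is a fixed real function, then the sets $\{\alpha\ge\tau\}$ form a class of VC dimension at most $\nu$.*
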